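\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,times}
\usepackage[hidelinks]{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\none}{\varnothing}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{\bf Detecting and Comparing Sources in Optimal Time\\ with a Constant Number of States}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a population of $n$ randomly interacting agents, some additional agents are immutable sources, each holding a bit. Dudek and Kosowski showed that constant-state agents, started in any configuration, can detect a source, or learn the bit of unanimous sources, in $O(\log^2 n)$ rounds. We reduce the time to $O(\log n)$ and allow the sources to disagree. For any fixed $\eps,\delta>0$, one constant-state protocol, independent of $n$, lets all but $\eps n$ agents learn whether a source exists and which bit has the majority. It works, with high probability, for every number $k\le n$ of sources and every margin of at least $\delta\sqrt k$. Both the time and the margin are of optimal order, even among protocols with unlimited memory. The number of states can be made $O(\log\log(1/\eps))$, which is optimal when rule probabilities are bounded below.

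The protocol is driven by a constant-state clock of period $\Theta(\log n)$ that needs no leader, junta or source. The clock obtains its time scale from the random fluctuations of the scheduler.
\end{abstract}

\section{Introduction}

A population that tracks a few authoritative agents faces two conflicting demands. It must amplify a signal that may come from a single agent, and it must forget that signal once it becomes obsolete. Dudek and Kosowski~\cite{DK} met both demands with constant memory, using an oscillator that runs only while a source is present.

When sources disagree, a third demand appears. The population must accumulate evidence for a logarithmic number of rounds before amplifying it, although no agent can count that far. We show that constant memory suffices for this as well, and that it costs only a constant factor in statistical efficiency.

\subsection{Problems and Model}

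We use randomized population protocols~\cite{AADFP}, as in~\cite{DK}. There are $n$ \emph{free} agents and $k\le n$ \emph{sources}. Of the sources, $k_+$ are in state $X_+$ and $k_-$ in state $X_-$. No rule creates or changes a source. In each \emph{step} a uniformly random ordered pair of distinct agents, the \emph{initiator} and the \emph{receiver}, interacts. A \emph{round} is $n+k$ steps. A protocol is \emph{universal} if its definition does not depend on the population. The initial states of the free agents are arbitrary. Put $\Delta=k_+-k_-$.

\begin{description}\itemsep0em
\item[Problem \textsc{Compare}, with parameter $\delta\in(0,1)$]
\item[Input States:] $X_+,X_-$.
\item[Promise:] $|\Delta|\ge\delta\sqrt k$.
\item[Question:] Answer $\none$ if $k=0$, and $\sgn\Delta$ otherwise.
\end{description}

This contains both problems of~\cite{DK}. In \textsc{Detection} only one type of source can occur, and in \textsc{BitBroadcast} exactly one type does. For $k\le\delta^{-2}$ the promise excludes only ties.

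\subsection{Our Results}

Our main result, Theorem~\ref{thm:main}, is a universal constant-state protocol that solves \textsc{Compare} in $O(\log n)$ rounds with high probability, with at most $\eps n$ agents in error. It retains the exactness guarantees of~\cite{DK}: the error for \textsc{Detection} is one-sided, and there is no error for \textsc{BitBroadcast}.

Theorem~\ref{thm:boost} achieves error $\eps$ with $O(\log\log(1/\eps))$ states. In particular, $O(\log\log n)$ states make every agent correct for polynomially many rounds. Theorem~\ref{thm:lb} gives matching lower bounds on time, margin and states.

\begin{table}[ht]\centering\small
\begin{tabular}{llllc}\toprule
&Sources&States&Rounds&Any start\\\midrule
\cite{DK}&none or unanimous&$O(1)$&$O(\log^2n)$&yes\\
\cite{ATU}&$k_\pm=\Omega(\log n)$, $|\Delta|=\Omega(k)$&$O(\log n)$&$O(\log n)$&yes\\
\cite{AAL}&$k=\Theta(n)$, $|\Delta|=\Omega(\sqrt{n\log n})$&$O(1)$&$O(\log n)$&no\\
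\cite{GGS}, all agents correct&$k=\Omega(\log n)$, $|\Delta|=\Omega(k)$&$O(\log\log n)$&$O(\log n)$&yes\\\midrule
Theorem~\ref{thm:main}&any $k$, $|\Delta|\ge\delta\sqrt k$&$O(1)$&$O(\log n)$&yes\\
Theorem~\ref{thm:boost}, all agents correct&any $k$, $|\Delta|\ge\delta\sqrt k$&$O(\log\log n)$&$O(\log n)$&yes\\\bottomrule
\end{tabular}\end{table}

Our constant number of states is vastly larger than the $55$ and $74$ states of~\cite{DK}, and our protocol keeps running when no source is present.

\subsection{Comparison to the State-of-the-Art}

\paragraph{Other work on the problems.}
Detection in $O(\log n)$ rounds with $O(\log n)$ states is due to Alistarh et al.~\cite{ADKSU}. Boczkowski, Korman and Natale~\cite{BKN} treated conflicting sources in a synchronous model, and Alistarh, T\"opfer and Uzna\'nski~\cite{ATU} treated them in ours. Both use memory that grows with $n$. For $k=\Theta(n)$, Amir, Aspnes and Lazarsfeld~\cite{AAL} showed that logarithmic time requires a margin of order $\sqrt n$, and that order $\sqrt{n\log n}$ suffices. We close this gap.

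G\k{a}sieniec, Grodzicki and Stachowiak~\cite{GGS} recently gave a leaderless clock and an adaptive majority protocol with $\Theta(\log\log n)$ states, improving on~\cite{BBHK}. Their protocols have deterministic rules and use a polynomial estimate of $n$. Their majority protocol tolerates slowly changing inputs, but needs a constant relative margin and logarithmically many inputs.

Section~5 of~\cite{DK} asks whether a detection protocol can have a polylogarithmic period when there are $\Theta(n)$ sources. Ours does, by Theorem~\ref{thm:clock}. The impossibility theorem of~\cite{DK} concerns protocols whose state counts stay within small polynomial factors. It does not apply to our protocol, in which some counts swing between $O(k+\log n)$ and $\Theta(n)$.

\paragraph{Originality of methods.}
We believe that two constructions are new: the constant-state clock, and an integrator that does not leak although a constant fraction of the agents misread the clock.

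Several ingredients are borrowed. Noise gives an attracting heteroclinic cycle a logarithmic period, as shown by Stone and Holmes~\cite{SH}. Encoding signed values as differences of concentrations is standard; see~\cite{OK}. Our cancellation and copying rules are those of approximate majority~\cite{AAE}. Clocked repetition of a majority computation appears in~\cite{BKN,BBHK}, in the latter with an urn process. The potential in Lemma~\ref{lem:escape} is also used in~\cite[Lemma~2.4]{GGS}, and doubly exponential level hierarchies occur in~\cite{GS,GGS}. The lower bounds adapt the sampling argument of~\cite{AAL} and the density argument of Doty~\cite{Doty}, which is also used in~\cite{GGS}.

\subsection{Other Related Work}

Constant-state clocks of logarithmic period have been built on a small set of distinguished agents~\cite{GS,DK,KU}. A clock that recovers from any configuration and synchronizes \emph{every} agent needs $\Omega(\log\log n)$ states~\cite{GGS}. We avoid this bound by synchronizing all but $\eps n$ agents.

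\section{Preliminaries: Building Blocks}\label{sec:blocks}

\subsection{Rules and Rates}

We describe protocols in continuous time. A rule of \emph{rate} $\rho$ is activated on each ordered pair by an independent Poisson process of intensity $\rho/n$. If the rate depends on the receiver's state, we activate the rule at a fixed upper bound on this rate and execute it with the appropriate probability. Only a free receiver changes state. A rule requires a free initiator unless it names a source.

The sequence of activations is an execution of a population protocol: in each step, choose one rule with probability proportional to its activation rate. Each unit of time contains $\Theta(n)$ steps, except with probability $\ee^{-\Omega(n)}$. Time and rounds therefore agree up to constant factors over any polynomial period.

\subsection{Dials and Estimates}

A \emph{real dial} is a register with values in $\{0,\pm1\}$. A \emph{complex dial} has values in $\{0,\pm1,\pm\ii\}$. We name a dial after its mean over the free agents. Let $\mu$ be the empirical distribution of the tuple of all dial values.

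Each agent stores the dial values of the last few initiators that it met in a fast \emph{sampling rule}. Their empirical distribution is the agent's \emph{estimate} $\hat\mu$. For a function $F$ of $\mu$, write $\hat F=F(\hat\mu)$. The length of this buffer and the sampling rate are large constants.

Consider a dial with mean $z$, and let $u$ be the fraction of agents in which it is $0$. The dial is specified by a continuous \emph{gain} $\lambda(\mu)$, which is real for a real dial, and by at most two \emph{feeds}. A feed consists of an attribute $o\in\{0,\pm1\}$ of the agents, a continuous real coefficient $\beta(\mu)$, and a direction $\iota\in\{1,\ii\}$. Put $u^*=\max\{u,1/5\}$. The rules are as follows, where $\xi$ is the initiator's value.
\begin{enumerate}\itemsep0em
\item[(D1)] At rate $600$, the receiver takes a uniformly random nonzero value.
\item[(D2)] At rate $10^6$, a receiver with value $-\xi$ takes value $0$.
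\item[(D3)] A receiver with value $0$ takes value $\xi$ at rate $(600+\re\hat\lambda)/\hat u^*$, and value $\ii\xi\sgn(\im\hat\lambda)$ at rate $|\im\hat\lambda|/\hat u^*$.
\item[(D4)] For each feed, a receiver with value $0$ takes value $\iota o\sgn\hat\beta$ at rate $|\hat\beta|/\hat u^*$, where $o$ is the initiator's attribute.
\end{enumerate}
These rules approximate the equation $\dot z=\lambda z+\sum\iota\beta\bar o$, where $\bar o$ is the mean of $o$. Errors in the estimates perturb only the coefficients. The approximation thus remains useful when $z$ is as small as $n^{-1/2}$.

\section{Overview of Protocol Designs}\label{sec:design}

\subsection{Main Routine: A Clock Driven by Noise}

Fix $Q\ge3$ and a small constant $\sigma>0$. The clock has a complex dial $w$, the \emph{hand}, and real dials $a_j$ for $j\in\Z_Q$, the \emph{timers}. They have no feeds. The position of the hand is $\phi=\frac Q{2\pi}\arg w$, taken modulo $Q$. \emph{Zone} $j$ is the arc $|\phi-j|\le1/4$.

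For $J\subseteq\Z_Q$, take the function of $\phi$ that is $1$ on the zones in $J$, is $0$ on the other zones, and is linear in between. Multiply it by $\min\{1,10|w|\}$ to obtain a continuous function $\chi_J$. Let $\psi$ be $1$ on $[0,0.1]$, $0$ on $[0.2,\infty)$, and linear in between. The gains are
\begin{gather*}
\lambda_{a_j}=\sigma\bigl(1-4|a_j|-502(1-\chi_{\{j\}})\bigr),\qquad
\lambda_w=\sigma\Bigl(1-4|w|+\frac{2\pi\ii}{Q}\,\omega\Bigr),\\
\text{where}\quad\omega=\min\{1,10|w|\}\Bigl(1-2\sum_j\psi(2|\phi-j|)\,\psi(|a_j|)\Bigr).
\end{gather*}
An agent \emph{displays} the integer nearest to $\hat\phi$, with an arbitrary choice if this is undefined.

The hand waits in zone $j$ until timer $j$ has grown to constant size. Meanwhile the next timer decays much faster. The waits therefore lengthen, until the timers decay all the way to the noise level $n^{-1/2}$.

\begin{theorem}\label{thm:clock}
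Fix $Q\ge3$, $A,c\ge1$ and $\eps>0$. For suitable parameters and a constant $C_0$, the following holds from any configuration, for any $k\le n$, with probability $1-O(n^{-c})$. An initial period of at most $C_0\ln n$ rounds is followed, up to round $n^c$, by consecutively numbered phases. Each phase lasts between $A\ln n$ and $C_0\ln n$ rounds. Throughout phase $j$, apart from its first $C_0$ rounds, all but $\eps n$ free agents display $j\bmod Q$.
\end{theorem}

\subsection{Protocol for \textsc{Compare}}

Take $Q=13$, number the phases of a \emph{cycle} $1,\dots,13$, and fix a small constant $\zeta>0$.

\paragraph{Flares.}
A \emph{flare} is a bit, together with a set of source types that \emph{seed} it and a set $J$ of phases. A seeding source lights the receiver's flare at rate $1/12$. An initiator whose flare is lit does so at rate $20\hat\chi_J/\zeta$. Any free initiator extinguishes it at rate $1$.

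Each source type seeds two \emph{presence flares} of its own, with $J=\Z_{13}\setminus\{1\}$ and $J=\Z_{13}\setminus\{7\}$. Both types seed the \emph{eraser}, with $J=\{1,2,3\}$, and the \emph{copier}, with $J=\{6,\dots,13\}$.

\paragraph{Opinions.}
Each agent has an \emph{opinion} in $\{0,\pm1\}$, whose mean we call $d$.
\begin{enumerate}\itemsep0em
\item[(O1)] At rate $1$, a source $X_\pm$ sets the receiver's opinion to $\pm1$.
\item[(O2)] At rate $\zeta$, an initiator with lit eraser sets the receiver's opinion to $0$.
\item[(O3)] At rate $1$, a receiver with opinion $0$ and lit copier copies the initiator's opinion.
\end{enumerate}
In each cycle the opinions are erased, collected afresh, and copied. For $k\le n/\log n$ this gives $d$ the correct sign. For larger $k$, only the time average of $d$ need have the correct sign, so we integrate $d$.

\paragraph{Integration and amplification.}
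We add four dials. The dial $v=r+\ii q$ is complex, and the others are real.
\begin{center}\small
\begin{tabular}{lll}\toprule
Dial&Gain&Feeds (attribute; coefficient; direction)\\\midrule
gate $b$&$1-4|b|-2(1-\chi_{\{7,8\}})$&none\\
integrator $v$&$1-4|v|$&gate value; $2b/\max\{1,16b^2\}$; $1$\\
&&opinion; $1/10$; $\ii$\\
amplifier $y_1$&$1-4|y_1|-2\chi_{\{10\}}$&imaginary part of integrator value; $1/50$; $1$\\
amplifier $y_2$&$1-4|y_2|-2\chi_{\{12\}}$&the same\\\bottomrule
\end{tabular}\end{center}
The coordinates $r$ and $q$ experience exactly the same gain, including its error, so the gain cancels in $q/r$. The gate resets this ratio. The gate then becomes polynomially small, and the ratio integrates $d$.

\paragraph{Answer.}
An agent considers a source type present if one of its two presence flares for that type is lit. It answers $\none$ if it considers no type present, and answers with the type if it considers just one present. Otherwise it answers $\sgn(\hat y_1+\hat y_2)$, breaking ties arbitrarily.

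\begin{theorem}[Protocol for \textsc{Compare}]\label{thm:main}
Fix $\eps,\delta\in(0,1/2]$ and $c\ge1$. For suitable parameters, this universal constant-state protocol has the following properties. They hold for every input with $k\le n$ and every initial configuration, with probability $1-O(n^{-c})$, for some $t_0=O(\log n)$.
\begin{enumerate}\itemsep0em
\item If a source type is absent, no agent ever answers with that type after round $t_0$. In particular, if $k=0$, all agents answer $\none$ forever.
\item If $k\ge1$ and $|\Delta|\ge\delta\sqrt k$, then at every step between rounds $t_0$ and $n^c$, all but $\eps n$ free agents answer $\sgn\Delta$.
\item With one more bit per agent, \textsc{BitBroadcast} is solved exactly: if just one source type is present, every free agent holds its bit forever after round $t_0$.
\end{enumerate}
\end{theorem}
Since the initial configuration is arbitrary, the theorem can be applied again from any later step, and after any change of the sources.

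\subsection{Reducing the Error}

\begin{theorem}\label{thm:boost}
Fix $\delta$ and $c$. For each integer $L\ge1$ there is a universal protocol with $O(L)$ states and nonzero rule probabilities $\Omega(1)$, with the following property. Let $n\ge2^L$. From any configuration satisfying the promise of \textsc{Compare}, with probability $1-O(n^{-c})$, at most $2^{-2^L}n$ agents are wrong at every step between rounds $O(\log n)$ and $n^c$. The implied constants do not depend on $L$.
\end{theorem}
If $L>\log_2\log_2n$, no agent is wrong during this period.

\section{Impossibility Results}

The following bounds apply to all protocols. These may depend on the population size, and may change the states of both free agents in a step.

\begin{theorem}\label{thm:lb}
Fix the initial states of the free agents.
\begin{enumerate}\itemsep0em
\item[(a)] Suppose that for a single source of either type, $2n/3$ agents are correct at round $t$ with probability at least $0.9$. Then $t\ge\frac12\ln(n/4)$.
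\item[(b)] Let $0<\Delta\le k/2$. Suppose that for both inputs with $k$ sources and margin $\pm\Delta$, more than $n/2$ free agents are correct at round $t$ with probability at least $1-p$. Then $t\ge\frac k{8\Delta^2}\ln\frac1{4p}$.
\item[(c)] Suppose that there are $S$ free states, that nonzero rule probabilities are at least $p$, and that the answer $\none$ can be produced from every configuration without sources. Put $\eps_S=(p/200S)^{2^S}$, and assume $\eps_S\ge n^{-1/4}$. Then with one source, with probability $1-o(1)$, at least $\eps_Sn$ agents answer $\none$ at some step within $2S$ rounds.
\end{enumerate}
\end{theorem}
By (b), time $O(\log n)$ with failure probability $O(1/n)$ requires $|\Delta|=\Omega(\sqrt k)$. Part (c) can be applied from any step. For fixed $p$ and $\eps\ge1/n$, keeping the wrong fraction below $\eps$ therefore requires $\eps_S<\eps^{1/4}$, that is, $S=\Omega(\log\log(1/\eps))$.

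The rest of the paper contains the proofs.

\section{Analysis of the Clock}\label{sec:clock}

\subsection{Preliminaries: From Drift to Trajectories}

Put
\[
H=n^{c+1},\qquad\ell=(2c+6)\ln n,\qquad\nu=\sqrt{\ell/n},\qquad T=\frac{\ln n}{3\sigma}.
\]
The letter $C$ denotes constants depending only on $c$ and $Q$. The parameters are chosen in the following order.
\begin{itemize}\itemsep0em
\item A large constant $B$, used only in the analysis.
\item $\zeta$, small in terms of $B,\delta,\eps$.
\item $\sigma$, so that $T\ge\ell/\zeta^2$ (and $T\ge2A\ln n$ for Theorem~\ref{thm:clock}).
\item An accuracy $\eta$, small in terms of all these.
\item The buffer length and the sampling rate.
\end{itemize}
Finally $n$ is large. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on all parameters, but are uniform in $k$. We work in $[0,H]$. Conclusions are needed only up to time $H/2$, so we ignore an unfinished last cycle.

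We consider processes $Y$ that change only at steps, by an amount determined by the configurations before and after the step. The \emph{drift} $\dot Y$ is the sum of rate times jump over the possible transitions. Similarly, $V(Y)$ is the sum of rate times squared jump.

\begin{lemma}\label{lem:drift}
Fix $Y$ and $\alpha>0$. With probability $1-O(n^{-c-3})$, every interval $[s,t]\subseteq[0,H]$ on which all possible jumps of $Y$ have size at most $1/\alpha$ satisfies
\[
\Bigl|Y_t-Y_s-\int_s^t\dot Y\Bigr|\le\alpha\int_s^tV(Y)+\frac\ell\alpha .
\]
\end{lemma}
\begin{proof}
Discard the jumps larger than $1/\alpha$. Let $M$ be the compensated sum of the remaining jumps, and let $V'$ be their contribution to $V(Y)$. Put $X=\pm\alpha M-\alpha^2\int V'$. Since $\ee^x\le1+x+x^2$ for $|x|\le1$, the process $\ee^X$ is a supermartingale. Hence, from any given step, $X$ ever rises by $\ell-1$ with probability at most $\ee^{1-\ell}$.

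Except with exponentially small probability, there are at most $n^{c+3}$ steps. Take a union bound over these steps and time $0$. The process $X$ is linear between steps and its jumps are at most $1$. It follows that $X_t-X_s\le\ell$ for all $s\le t\le H$.
\end{proof}

We use the lemma for $O(\log n)$ pairs $(Y,\alpha)$ and assume that all its conclusions hold. They hold for all intervals at once, so endpoints need not be stopping times. Two cases recur.

\emph{Counts.} Let $Z$ be a count with unit jumps, which increases at rate $Z^\uparrow$ and decreases at rate $Z^\downarrow$. Taking $\alpha=1/2$ gives
\begin{equation}\label{eq:count}
\int_s^t\bigl(\tfrac12Z^\uparrow-\tfrac32Z^\downarrow\bigr)-2\ell\ \le\ Z_t-Z_s\ \le\ \int_s^t\bigl(\tfrac32Z^\uparrow-\tfrac12Z^\downarrow\bigr)+2\ell .
\end{equation}
We call the integrands the \emph{lower} and \emph{upper drift}.

\emph{Smooth functions.} Let $Y$ be a function of $\mu$, considered in a region where its first two derivatives are bounded by $C$. The dial rules have total rate at most $C$. So the jumps of $Y$ and $V(Y)$ are at most $C/n$, and $\dot Y$ obeys the chain rule up to $C/n$. Taking $\alpha=\sqrt{n\ell}$ gives
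\begin{equation}\label{eq:smooth}
\Bigl|Y_t-Y_s-\int_s^t\dot Y\Bigr|\le C\nu(1+t-s).
\end{equation}

\begin{lemma}[Comparison]\label{lem:comp}
Suppose that on an interval, $Y_t-Y_s\le\int_s^tf+\Theta$ for all $s\le t$, and that the jumps of $Y$ are at most $\Theta$. Let $U$ be continuous and piecewise $C^1$, with $Y\le U$ initially. If $f\le U'$ whenever $U<Y<U+3\Theta$, then $Y<U+3\Theta$ throughout.
\end{lemma}
\begin{proof}
Let $t$ be the first time of failure, and let $s$ be the supremum of the earlier times with $Y\le U$. Then $Y_s\le U_s+\Theta$, and $f\le U'$ on $(s,t)$. Thus $Y_t\le U_t+2\Theta$, a contradiction.
\end{proof}

The proof uses the hypotheses only while $Y$ is in the band above $U$. Lower bounds are symmetric. If $f\le\beta-\kappa Y$ whenever $Y>0$, with $\beta\ge0$ and $\kappa>0$, the lemma gives
\begin{equation}\label{eq:lin}
Y_t\le|Y_0|\ee^{-\kappa t}+\beta\min\{t,1/\kappa\}+3\Theta .
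\end{equation}
In particular, a count with upper drift at most $-\kappa Z$ hits $0$ within time $C\ell/\kappa$. Indeed, it falls to $7\ell$ by~\eqref{eq:lin}, and its upper drift is at most $-\kappa$ until it vanishes.

Below, every passage from a drift inequality to a bound on a trajectory is an application of Lemma~\ref{lem:comp}. We have $\Theta=2\ell$ for counts. For smooth functions $\Theta=C\nu$, and the drift is perturbed by $C\nu$.

\subsection{Properties of Estimates and Dials}

\begin{lemma}\label{lem:sample}
The sampling parameters can be chosen so that, with probability $1-\ee^{-\Omega(n)}$, the following holds throughout $[1,H]$. All but $\eta n$ agents have $\|\hat\mu-\mu\|_1\le\eta$. For each of finitely many prescribed continuous functions $F$, the average of $|\hat F-F|$ over the agents is at most $\eta/2$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the total activation rate of the dial rules. Fix a small $\tau>0$ and a time $t\ge1$. Condition on the configuration at time $t-\tau$, and on the set $S$ of receivers of dial rules activated in $[t-\tau,t]$. By a Chernoff bound we may assume that $|S|\le2\Gamma\tau n$.

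Let $h$ be the buffer length. Call an agent good if the following three conditions hold: it samples at least $h$ times in this interval; at most $3\Gamma\tau h$ of its last $h$ initiators lie in $S$; and the dial values of these initiators at time $t-\tau$ have empirical distribution within $\tau$ of $\mu_{t-\tau}$.

Goodness depends only on the agent's own sampling activations, so it is independent across agents. It has probability at least $1-\tau$ if first $h$, and then the sampling rate, is large. Hence all but $2\tau n$ agents are good, except with probability $\ee^{-\Omega(n)}$. The estimate of a good agent is within $C\tau$ of $\mu_t$.

Apply this on a grid of times of constant mesh. Choose the mesh so fine that, with the same probability, at most $\tau n$ sampling or dial activations occur between consecutive grid points. Both claims now follow by uniform continuity, if $\tau$ is small.
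\end{proof}

We assume this event too. The rest of Sections~\ref{sec:clock} and~\ref{sec:compare} is deterministic.

\begin{lemma}\label{lem:dial}
After time $O(1)$, every dial of Section~\ref{sec:design} satisfies $|z|\le1/2$ and
\[
\dot z=gz+\sum_{\mathrm{feeds}}\iota\bigl(\beta'\bar o+O(1/n)\bigr),\qquad|g-\lambda(\mu)|\le\eta,\quad|\beta'-\beta(\mu)|\le\eta .
\]
Here $g$ and $\beta'$ vary with time. The coefficient $\beta'$ is real, and $g$ is real if $\lambda$ is real-valued.
\end{lemma}
\begin{proof}
Rule (D1) contributes $-600(1-1/n)z$ to the drift, and (D2) contributes $0$. Rule (D3) contributes $z\cdot\frac1n\sum(600+\hat\lambda)/\hat u^*$, where the sum is over agents with value $0$. Rule (D4) is similar, with an error $O(1/n)$ because an agent does not meet itself. Put $\vartheta=u/u^*\le1$. By Lemma~\ref{lem:sample}, the formula holds with $g$ within $\eta$ of $-600+\vartheta(600+\lambda)$ and $\beta'$ within $\eta$ of $\vartheta\beta$. It remains to show that $|z|\le1/2$ and $\vartheta=1$.

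Let $\sigma_z=\sigma$ for the dials of the clock, and $\sigma_z=1$ for the others. By inspection, $|\lambda|\le600$, $\re\lambda\le\sigma_z(1-4|z|)$, $|\beta|\le1/2$ and $\sum|\beta\bar o|\le\sigma_z/4$. Also $\re g\le\re\lambda+\eta$. For $|z|\ge0.45$, the drift of $|z|$ is therefore at most $(-0.36+0.25)\sigma_z+4\eta\le-\sigma/10$. So $|z|\le1/2$ after time $O(1)$.

Let $u_\xi$ be the fraction of agents with value $\xi$. Rule (D2) contributes $10^6$ times
\[
2(u_1u_{-1}+u_{\ii}u_{-\ii})=\tfrac12\bigl((u_1+u_{-1})^2+(u_{\ii}+u_{-\ii})^2-|z|^2\bigr)\ge\tfrac14(1-u)^2-\tfrac18
\]
to $\dot u$. For $u\le1/4$ the right side is at least $1/64$, while the other rules subtract less than $10^4$ from $\dot u$. Hence $u\ge1/5$ after one more unit of time.
\end{proof}

\begin{lemma}[Escape from zero]\label{lem:escape}
Fix $\kappa\in(0,1]$. A dial without feeds cannot have $\re g\ge\kappa$ throughout an interval of length $C\ell/\kappa$.
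\end{lemma}
\begin{proof}
Let $X=n|z|^2$. Its jumps are at most $4|z|+4/n\le8$, so $V(X)\le C_1(X+1/n)$ for an absolute constant $C_1\ge4$. On such an interval $\dot X\ge2\kappa X+1$, where the last term comes from the squared jumps of (D1).

Let $K=5C_1/\kappa$ and $Y=\ln(X+K)$. For $|x|\le1/2$ we have $\ln(1+x)\ge x-x^2$ and $|\ln(1+x)|\le2|x|$. Therefore
\[
\dot Y-V(Y)\ge\frac{2\kappa X+1}{X+K}-\frac{5V(X)}{(X+K)^2}\ge\frac{\kappa X+1/2}{X+K}\ge\frac1{2K}.
\]
The range of $Y$ has length at most $\ln n$. Lemma~\ref{lem:drift} with $\alpha=1$ bounds the length of the interval by $2K(\ell+\ln n)$.
\end{proof}

\subsection{Motion of the Hand}

While $|w|\le0.21$, the hand has $\re g\ge\sigma/10$. By Lemma~\ref{lem:escape}, $|w|$ reaches $0.21$ within time $O(\log n)$. It then stays above $0.2$. From that moment we lift $\phi$ to the real line. For integers $j$ exceeding its initial value by at least $1$, let $s_j$ be the first time with $\phi\ge j$. \emph{Phase} $j$ is the interval $[s_{j-1},s_j)$.

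\begin{lemma}\label{lem:phase}
From some phase that starts at time $O(\log n)$ onward, every phase has length between $T$ and $CT$. During phase $j$ we have $j-5/4\le\phi<j$. After the first $8/\sigma$ time units of the phase, $\phi$ is in zone $j$.
\end{lemma}
\begin{proof}
In this proof we measure time in units of $1/\sigma$. The drift of $\phi$ is then within $0.05$ of $\omega$. We have $\omega=1$ at distance at least $0.1$ from the integers. So once $\phi$ reaches $j-0.2$, it stays above $j-1/4$. Once it reaches $j+0.2$, it proceeds to $j+0.8$ within one unit.

Between the first visits to $j-0.2$ and to $j+0.2$, the hand is in zone $j$. There, by Lemma~\ref{lem:escape}, $|a_j|$ reaches $0.21$ within $C\ell$ units and then stays above $0.2$. This makes $\omega=1$. Thus the hand advances by $1$ within $C\ell$ units, which proves the upper bound.

We claim that $|a_j|\ge0.05$ at time $s_j$. Otherwise, since all drifts are bounded, \eqref{eq:smooth} gives $|a_j|\le0.1$ and $|\phi-j|\le0.05$ on an interval of constant length ending at $s_j$. On that interval $\omega=-1$, so $\phi$ was larger at its start than at $s_j$. This contradicts the definition of $s_j$.

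In zone $j$, the drift of $|a_j|$ is at least $0.03$ on $[0.04,0.21]$. Within $6$ units after $s_j$, either $|a_j|$ has risen above $0.2$ for the rest of the visit, or $\phi$ has reached $j+0.2$. In both cases $\phi$ reaches $j+0.8$ within $8$ units after $s_j$. This proves the claims about $\phi$.

Let $\tau_j$ be the length of phase $j$. Since $\omega\le1$, we have $\tau_j\ge0.9$. The phase ends with a stay in zone $j$ of length at least $\max\{\tau_j-8,0.18\}\ge\tau_j/50$. During that stay, timer $j+1$ has $g\le-500$ in our units. So $|a_{j+1}|\le\ee^{-10\tau_j}+O(\nu)$ at time $s_j$. At all times $g\le1.1$, so the claim above gives
\[
0.05\le\ee^{1.1\tau_{j+1}}\bigl(\ee^{-10\tau_j}+O(\nu)\bigr).
\]
One of the two terms on the right is at least $0.025$. Hence $\tau_{j+1}\ge\min\{2\tau_j,\frac13\ln n\}$. The phases shorter than $\frac13\ln n$ units therefore come first, and their total length is $O(\log n)$.
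\end{proof}

If $|w|\ge0.2$ and $\phi$ is in zone $j$, every agent whose estimate is within $\eta$ displays $j$. Theorem~\ref{thm:clock} follows from Lemmas~\ref{lem:sample} and~\ref{lem:phase}.\qed

\section{Analysis of the Protocol for \textsc{Compare}}\label{sec:compare}

We consider only cycles to which Lemma~\ref{lem:phase} applies.

\subsection{Flares}

\begin{lemma}\label{lem:flare}
Let $Z$ count the agents in which a given flare is lit, and let $k'$ be the number of its seeding sources. Consider a run of consecutive phases. The following hold from the end of its first phase to the end of the run.
\begin{enumerate}\itemsep0em
\item If all its phases are in $J$ and $k'\ge1$, then $Z\ge(1-\zeta)n$.
\item If none of its phases is in $J$, then $Z\le k'/2+7\ell$. If also $k'=0$, then $Z=0$ forever.
\end{enumerate}
\end{lemma}
\begin{proof}
After the first $8/\sigma$ time units of the run, $\chi_J=1$ in the first case and $\chi_J=0$ in the second. In both cases $Z^\downarrow=(1-1/n)Z$.

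In the first case, while $Z\le(1-\zeta/2)n$, Lemma~\ref{lem:sample} gives
\[
Z^\uparrow\ge\zeta/24+(20/\zeta)(\zeta/2-\eta)Z\ge\zeta/24+5Z.
\]
The lower drift is thus at least $\zeta/48+Z$. Compare $Z$ with the solution of $U'=\zeta/48+\max\{0,U-6\ell\}$, $U_0=0$, stopped at $(1-\zeta/2)n$. It reaches that level within time $C\ell/\zeta\le T/2$.

In the second case $Z^\uparrow\le k'/12+20\eta Z/\zeta$, so the upper drift is at most $k'/8-Z/4$. Apply~\eqref{eq:lin}. If $k'=0$, then $Z$ hits $0$ within time $C\ell$, and no rule can light the flare again.
\end{proof}

\subsection{Opinions}

Until Section~\ref{sec:finish}, assume that $k\ge1$ and, by symmetry, that $\Delta\ge\delta\sqrt k$. Put
\[
\theta=\Delta/k\ge\delta/\sqrt k,\qquad x=k/n,\qquad m=\min\{n,kT\},\qquad\varrho=\sqrt{\ell/m}.
\]
Then $\nu\le\varrho\le\zeta$. Since $m^3\le k^2T^2n$ and $\ell T^2=o(n)$, we have
\begin{equation}\label{eq:small}
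\ell m/n=o(\varrho k).
\end{equation}
Let $N$ be the number of nonzero opinions. Let $E=nd-\theta N$ and $e=E/N$, so that $d=(N/n)(\theta+e)$. The opinion written by (O1) has mean $\theta$.

\begin{lemma}\label{lem:opinion}
During phases $8$--$13$ we have $N\ge(1-7\zeta)n$ and $|e|\le C\varrho$. If $m=n$, then for every interval $[s,t]$ within these phases and every measurable weight $\gamma$ with $|\gamma-1|\le\zeta$,
\begin{equation}\label{eq:avg}
\int_s^t\gamma d\ \ge\ \frac{\theta(t-s)}2-\frac{C\zeta T}{\sqrt k}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:flare}, the eraser count is at least $(1-\zeta)n$ in phases $2$--$3$, and at most $k/2+7\ell$ in phases $5$--$13$. The copier count is at most $k/2+7\ell$ in phases $2$--$5$, and at least $(1-\zeta)n$ in phases $7$--$13$.

\smallskip\noindent\emph{Step 1: $N\le Cm$ in phases $3$--$5$.}
In phases $2$--$5$ we have $N^\uparrow\le3k/2+7\ell N/n$. In phase $2$ also $N^\downarrow\ge\zeta N/2$, so the upper drift is at most $3k-\zeta N/5$. That phase therefore ends with $N\le15k/\zeta+7\ell\le CkT$.

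Afterwards, by~\eqref{eq:small}, the upper drift is at most $3k$ as long as $N=O(m)$. This proves the claim if $m=kT$, and the claim is trivial if $m=n$. In particular, $N^\uparrow\le2k$ in phases $3$--$5$.

\smallskip\noindent\emph{Step 2: $|E|\le C\varrho m$ at the end of phase $5$.}
Within phases $3$--$5$, Step 1 and~\eqref{eq:count} give $\int_s^tN^\downarrow\le C(m+k(t-s))$. The jumps of $E$ are at most $2$, and $V(E)\le4(k+N^\uparrow+N^\downarrow)$. By Lemma~\ref{lem:drift} with $\alpha=\varrho$, the increment of $E$ differs from its integrated drift by at most $C\varrho(m+k(t-s))$.

Let $z_1$ be the density of lit erasers. Let $z_2\le x/2+7\ell/n$ be the density of agents with opinion $0$ and lit copier. Rules (O1)--(O3) give
\[
\dot E=-(x+\zeta z_1-z_2)E+O(N/n).
\]
For $Y=\pm E>0$, it follows from~\eqref{eq:small} and $|E|\le2N$ that $\dot Y\le-\kappa Y+\varrho k$. Here $\kappa=(x+\zeta)/2$ in phase $3$, and $\kappa=x/2$ in phases $4$--$5$.

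Apply~\eqref{eq:lin} to phase $3$, and then to phases $4$--$5$. In the first application the initial value contributes at most $2n\ee^{-\zeta T/2}\le1$. In each application the other terms contribute at most $C\varrho k\min\{T,1/x\}+C\varrho m\le C\varrho m$.

\smallskip\noindent\emph{Step 3: lower bounds on $N$.}
In phases $5$--$13$ we have $N^\downarrow\le\zeta N(x/2+7\ell/n)$. While $N\le m/4$, this is at most $\zeta k$, and $N^\uparrow\ge3k/4$. The lower drift is then at least $k/4$. So $N\ge m/4-6\ell\ge m/5$ from the end of phase $5$ through phase $13$. With Step 2, this gives $|e|\le C\varrho$ at the end of phase $5$.

In phases $7$--$13$ we have $N^\uparrow\ge N(1-N/n-\zeta)$ and $N^\downarrow\le\zeta N$. The lower drift is at least $\zeta N$ while $N\le(1-6\zeta)n$. Since $m/5\ge12\ell$, the count $N$ reaches $(1-7\zeta)n$ within time $C\ell/\zeta\le T$ and stays above that level.

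\smallskip\noindent\emph{Step 4: $|e|\le C\varrho$ in phases $6$--$13$.}
Copying a uniformly random nonzero opinion does not change $e$ in expectation, and neither does erasing one. The erasure rates of different agents differ by at most $1/n$, which contributes $O(1/n)$ to the drift.

Rule (O1) contributes $-x(n-N)e/(N+1)$ through receivers with opinion $0$, and $-xe$ through the others. Thus
\begin{equation}\label{eq:e}
\dot e=-\kappa e+O(1/n),\qquad\kappa=x\,\frac{n+1}{N+1}\ge x .
\end{equation}
The jumps of $e$ are at most $C/N$, so $V(e)\le C(k+N^\uparrow+N^\downarrow)/N^2$. By Step 3 and~\eqref{eq:small}, we have $(k+N^\downarrow)/N^2\le Ck/m^2$. To bound the remaining term, apply Lemma~\ref{lem:drift} to $1/N$ with $\alpha=m^2/100$. This gives
\[
\frac12\int_s^t\frac{N^\uparrow}{N(N+1)}\le\frac1{N_s}+\frac32\int_s^t\frac{N^\downarrow}{N(N-1)}+\frac{100\ell}{m^2}.
\]
Consequently
\begin{equation}\label{eq:var}
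\int_s^tV(e)\le\frac{C(m+k(t-s))}{m^2}.
\end{equation}
Lemma~\ref{lem:drift} with $\alpha=\varrho m$ now bounds the error in the increment of $e$ by $C\varrho(1+k(t-s)/m)$. By~\eqref{eq:small}, this also absorbs the term $O(1/n)$ in~\eqref{eq:e}. Then~\eqref{eq:lin} gives $|e|\le C\varrho+C\varrho(k/m)\min\{T,1/x\}\le C\varrho$.

\smallskip\noindent\emph{Step 5: time averages.}
Let $m=n$, so that $kT\ge n$ and $\varrho=\nu$. All integrals below are over subintervals of phases $8$--$13$. Put $\Xi=\sqrt{\ell kT}/n$. Then $\varrho\le\Xi$, $T/n=o(\Xi)$ and $\Xi/x\le\zeta T/\sqrt k$.

By~\eqref{eq:var}, $\int V(e)\le CkT/n^2$. Lemma~\ref{lem:drift} with $\alpha=\ell/\Xi$, together with~\eqref{eq:e} and Step 4, gives
\[
\Bigl|\int\frac\kappa x\,e\Bigr|\le\frac{C\Xi}x\le\frac{C\zeta T}{\sqrt k}.
\]

Next let $Y=\sqrt{e^2+1/n}\le C\varrho$. As a function of $e$, its first derivative is at most $1$ in absolute value and its second is at most $\sqrt n$. Hence $V(Y)\le V(e)$ and $\dot Y\le-xe^2/Y+\sqrt n\,V(e)+O(1/n)$. The same value of $\alpha$ gives
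\[
x\int e^2/Y\le C\Xi+CxT/\sqrt n.
\]
Since $|e|\le Y\le e^2/Y+n^{-1/2}$ and $k\le n$, we obtain $\int|e|\le CT/\sqrt k$.

Finally, $\gamma d=\tilde\gamma(\theta+e)$ with $\tilde\gamma=\gamma N/n\ge1/2$. Both $\tilde\gamma$ and $\kappa/x$ are within $8\zeta$ of $1$. So $|\int\tilde\gamma e|\le|\int(\kappa/x)e|+16\zeta\int|e|\le C\zeta T/\sqrt k$, which proves~\eqref{eq:avg}.
\end{proof}

\subsection{The Integrator and the Amplifiers}

\begin{lemma}\label{lem:int}
During phases $10$--$13$ we have $q\ge B\nu/500$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dial}, up to terms $O(1/n)$,
\[
\dot r=gr+f,\qquad\dot q=gq+\beta'd .
\]
Here $g$ is real and within $\eta$ of $1-4|v|$, and $|\beta'-1/10|\le\eta$. The gate term $f$ satisfies $|f-\min\{2b^2,1/8\}|\le\eta$ and $|f|\le|b|$.

By Lemma~\ref{lem:escape}, $|b|$ reaches $0.21$ in phase $7$. It stays above $0.2$ through phase $8$, where therefore $0.07\le f\le0.13$. For $r\le0$ we have $gr\ge-|r|(1-4|r|)-\eta\ge-1/16-\eta$. For $0\le r\le0.06$ we have $gr\ge-0.061$. Thus $\dot r\ge0.005$ whenever $r\le0.06$. So $r\ge0.05$ during phase $8$, apart from an initial time $O(1)$.

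Where $r\ge0.04$, the ratio $Y=q/r$ is a smooth function, and $g$ cancels from its drift:
\begin{equation}\label{eq:ratio}
\dot Y=\frac{\beta'd-fY}r+O(1/n).
\end{equation}

\smallskip\noindent\emph{Case 1: $\theta\ge B\varrho$.}
Then $\theta\ge B\nu$. Lemma~\ref{lem:opinion} gives $d\ge\theta/4$, and hence $\beta'd\ge\theta/50$, in phases $8$--$13$. In phase $8$, whenever $r\ge0.05$ and $Y\le\theta/10$, the main term of~\eqref{eq:ratio} is at least $(\theta/10-Y)/10$. By~\eqref{eq:lin}, that phase ends with
\[
Y\ge\theta/10-11\ee^{-T/20}-C\nu\ge\theta/20,
\]
and so with $q\ge\theta/400$. Afterwards $\dot q\ge\theta/100$ whenever $0\le q\le\theta/400$. Therefore $q\ge\theta/400-C\nu\ge B\nu/500$ through phase $13$.

\smallskip\noindent\emph{Case 2: $\theta<B\varrho$.}
If $m=kT$, then $\varrho\le\zeta/\sqrt k\le\zeta\theta/\delta\le\theta/B$, a contradiction. So $m=n$, and $|d|=O(\nu)$ in phases $8$--$13$. By~\eqref{eq:ratio} and~\eqref{eq:lin}, phase $8$ ends with $|Y|=O(\nu)$.

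Measure $t$ from the start of phase $9$. After time $8/\sigma$ and through phase $13$, the gain of the gate is at most $-1$. Thus $|f|\le|b|=O(\ee^{-t/2}+\nu)$, and $\int|f|=O(1)$. As long as $r\ge0.04$, Gronwall's inequality with~\eqref{eq:smooth} and~\eqref{eq:ratio} gives $|Y_t|=O(\nu(1+t))$.

It follows that $q=o(1)$ and $|\dot r-r(1-4r)-f|\le\eta$. Since $f\ge-\eta$, the value of $r$ never falls to $0.04$. Moreover, $|r-1/4|\le\zeta/10$ from time $t_1=T^{1/4}$ on. From then on $\beta'/r=\frac25\gamma$ with $|\gamma-1|\le\zeta$.

We have $|Y_{t_1}|=O(\nu T^{1/4})$ and $\int_{t_1}^t|fY|/r=O(\nu)$. Both are $o(T/\sqrt n)$. Lemma~\ref{lem:drift} with $\alpha=\sqrt{n\ell/T}$ bounds the error in the increment of $Y$ by $C\sqrt{\ell T/n}\le C\zeta T/\sqrt n$. In phases $10$--$13$ we have $t\ge T$, so~\eqref{eq:avg} gives
\[
Y_t\ge\frac{\theta(t-t_1)}5-\frac{C\zeta T}{\sqrt k}\ge\frac{\delta T}{10\sqrt k}.
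\]
Hence $q\ge\delta T/(50\sqrt n)$. This exceeds $B\nu/500$ for large $n$, because $T/\sqrt\ell\to\infty$.
\end{proof}

\begin{lemma}\label{lem:amp}
From the end of the first complete cycle on, $y_1+y_2\ge0.2$.
\end{lemma}
\begin{proof}
Put $p=B\nu/30000$. By Lemmas~\ref{lem:dial} and~\ref{lem:int}, in phases $10$--$13$ we have $\dot y_1\ge gy_1+p$, with $g\ge-4$. So $\dot y_1\ge p/2$ whenever $0\le y_1\le p/8$. Within these phases, once $y_1\ge p/9$, it therefore stays above $p/10$.

In phase $10$, after time $8/\sigma$, we have $g\le-1/2$. Then $\dot y_1\ge(p/8-y_1)/2$ whenever $y_1\le p/8$. By~\eqref{eq:lin}, the phase ends with $y_1\ge p/8-\ee^{-T/4}-C\nu\ge p/9$.

In phase $11$, after time $8/\sigma$, we have $\dot y_1\ge y_1/10+p$ on $[0,0.21]$. So $y_1$ reaches $0.205$ within a further time $C\ell\le T/2$. Until the next phase $10$, its drift on $[0.2,0.21]$ is at least $0.02$, whatever the value of $q\in[-1/2,1/2]$. It therefore stays above $0.2$.

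By induction over cycles, $y_1$ remains positive, and $y_1\ge0.2$ outside phases $10$--$11$. The same argument shows that $y_2$ remains positive, and that $y_2\ge0.2$ outside phases $12$--$13$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

Two complete cycles end within time $O(\log n)$. If a type is absent, Lemma~\ref{lem:flare} shows that both its presence flares are then extinct forever. This proves part~1.

If a type is present, one of its presence flares is lit in $(1-\zeta)n$ agents outside phases $1$--$2$, and the other outside phases $7$--$8$. Let $\Delta\ge\delta\sqrt k>0$. By Lemma~\ref{lem:amp}, an agent answers $+$ if it considers $X_+$ present and its estimate is within $\eta$. This excludes at most $(\zeta+\eta)n\le\eps n$ agents, which proves part~2.

For part~3, let the extra bit copy the initiator's answer at rate $1$, unless that answer is $\none$. Unanimous sources satisfy the promise. By parts~1 and~2, after time $O(\log n)$ the number $W$ of wrong bits never increases, and its upper drift is at most $-W/5$. So it vanishes within a further time $C\ell$.\qed

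\section{Analysis of Error Reduction}

We prove Theorem~\ref{thm:boost}. Run the protocol of Theorem~\ref{thm:main} with $\eps=10^{-3}$, and call its answers \emph{provisional}. Put $I=\lceil8c+12\rceil$ and $L'=L+I+10$. Each agent also holds a \emph{candidate} answer, a \emph{level} $h\in\{0,\dots,L'\}$ and a final answer. We add three rules.
\begin{enumerate}\itemsep0em
\item[(E1)] At rate $20$: if the initiator's provisional answer differs from the receiver's candidate, the receiver adopts it as its candidate, at level $0$.
\item[(E2)] At rate $1$: if the initiator has the same candidate and level $h'\ge h$, the receiver moves from level $h$ to level $\min\{L',\max\{h',h+1\}\}$.
\item[(E3)] At rate $1$: if the initiator has level $L'$, its candidate becomes the receiver's final answer.
\end{enumerate}
We start the analysis at the time $O(\log n)$ after which at most $n/1000$ provisional answers are wrong.

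\paragraph{Wrong candidates.}
Let $U_h$ count the agents with a wrong candidate and level at least $h$. Then $U_h^\downarrow\ge19U_h$ and $U_0^\uparrow\le n/50$. So $U_0\le n/100$ after time $O(1)$. For $h\ge1$,
\[
U_h^\uparrow\le U_h+U_{h-1}^2/n,
\]
so the upper drift of $U_h$ is at most $1.5\,U_{h-1}^2/n-8U_h$.

Put $u_h=2^{-2^h}n$, and let $h^*$ be the first index with $u_{h^*}\le n^{3/4}$. Then $u_{h^*}>\sqrt n$. Let $h\le\min\{h^*,L'\}$. Once $U_{h-1}\le u_{h-1}$ holds, \eqref{eq:lin} gives $U_h\le u_h$ after a further time $2^h$. These times sum to $O(\log n)$.

Suppose that $L'\ge h^*+I$. Start from a deterministic time $O(\log n)$ by which the preceding bounds hold. Kill the process if $U_{h^*}>n^{3/4}$, or if more than $n/1000$ provisional answers are wrong. Before time $H/2$ this has probability $O(n^{-c})$. Let $\bar U_h$ be the expectation of $U_h$, counted as $0$ after killing. For $h>h^*$,
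\[
\bar U_h'\le n^{-1/4}\bar U_{h-1}-18\bar U_h .
\]
By induction, $\bar U_{h^*+i}\le n^{1-i/4}$ for all $i\le I$, after a further time $O(\log n)$. The expected value of $U_{h^*+I}$ at that time, plus the expected number of its later increases, is at most $(1+2H)n^{1-I/4}=O(n^{-c-1})$. So, with the required probability, $U_{L'}=0$ from then until time $H/2$.

\paragraph{Correct candidates.}
Let $G_h$ count the agents with the correct candidate and level at least $h$. We have $G_0\ge0.99n$ and $G_h^\downarrow\le G_h/50$. If $G_{h-1}\ge n/2$ and $G_h\le0.6n$, then
\[
G_h^\uparrow\ge0.39\,G_h+\max\{0,n/2-G_h\}^2/n-1 .
\]
The lower drift is then at least $n/40$. Each level therefore takes time at most $24$, and $G_{L'}\ge n/2$ after time $O(L')=O(\log n)$.

\paragraph{Final answers.}
The number $W$ of wrong final answers now has upper drift at most $1.5\,U_{L'}-W/5$. If $u_L\ge n^{0.8}$, we use $U_{L'}\le\max\{u_{L'},n^{3/4}\}\le u_L/100$. By~\eqref{eq:lin}, $W\le7.5\,u_L/100+7\ell\le u_L$ after time $O(\log n)$.

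Otherwise $u_{L+1}<n^{0.6}$, so $h^*\le L+1$ and $U_{L'}=0$. Then $W$ vanishes within time $C\ell$ and remains $0$.\qed

\section{Proof of the Impossibility Results}

\paragraph{Part (a).}
Couple the two executions, using the same pairs and the same random choices. Mark the source, and mark any agent that interacts with a marked agent. Unmarked agents have equal states in the two executions.

Each step multiplies the expected number of marked agents by at most $1+2/(n+1)$, so this number is at most $\ee^{2t}$ at round $t$. With probability at least $0.8$ both executions succeed, and then at least $n/3$ agents are marked. Thus $\ee^{2t}\ge n/4$.

\paragraph{Part (b).}
The sequence of interacting pairs, with the identities of the sources hidden, has the same law for both inputs. The states of the free agents are determined by this sequence, by independent random choices, and by the source types met by free agents. Given the sequence, these types are independent signs of mean $\pm\theta$, where $\theta=\Delta/k\le1/2$. Their expected number is at most $2kt$.

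Each sign contributes $\theta\ln\frac{1+\theta}{1-\theta}\le4\theta^2$ to the Kullback--Leibler divergence. The total divergence is thus at most $8t\Delta^2/k$. The Bretagnolle--Huber inequality~\cite{BH} states that $P(\mathcal A)+P'(\mathcal A^c)\ge\frac12\exp(-\mathrm{KL}(P\|P'))$ for all laws $P,P'$ and events $\mathcal A$. It gives $2p\ge\frac12\exp(-8t\Delta^2/k)$, as required.

\paragraph{Part (c).}
Let each ordered pair interact at rate $1/n$, so that each agent interacts at rate $2$. Some free state $A_0$ has density at least $1/S$. The answer $\none$ can be produced from the configuration in which all agents are in state $A_0$. So there are states $A_0,\dots,A_h$ with $h<S$, where $A_h$ answers $\none$ and each $A_{j+1}$ is produced by a rule from two of $A_0,\dots,A_j$.

Let $\pi_0=1/S$ and $\pi_{j+1}=p\pi_j^2/200$. Then $\pi_j\ge(p/200S)^{2^j}\ge\eps_S\ge n^{-1/4}$ for $j\le S$. The densities have jumps at most $2/n$, so they obey~\eqref{eq:smooth} with probability $1-o(1)$.

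Suppose that $A_0,\dots,A_j$ have density at least $\pi_j$ at time $j$. Every density $y$ has $\dot y\ge-2y$. So these densities stay above $\ee^{-2}\pi_j-C\nu\ge\pi_j/8$ until time $j+1$. During this interval, the density of $A_{j+1}$ satisfies $\dot y\ge p\pi_j^2/64-2y-1/n$. It is therefore at least $\pi_{j+1}$ at time $j+1$.

By induction, $A_h$ has density at least $\eps_S$ at time $h$. With probability $1-o(1)$, this time falls within the first $2S$ rounds.\qed

\end{document}
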